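\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{definition}[prop]{Definition}
\newtheorem*{main_thm}{Main Theorem}
\newtheorem*{garding_thm}{G\aa rding's Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lin}{\langle}
\newcommand{\rin}{\rangle}
\newcommand{\Lp}{\Lambda_{+}}
\newcommand{\Lpp}{\Lambda_{++}}
\newcommand{\COR}{\mathrm{COR}}
\newcommand{\pf}{\noindent {\bf Proof:} }
\newcommand{\done}{\hfill $\Box$ \vspace{3mm}}

\begin{document}

\title[Degree Bounds for Hyperbolic Relaxations]{An Exponential Degree Bound for Exact and \\ Approximate Hyperbolic Programming Relaxations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
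We prove that a hyperbolic programming relaxation which approximates integer least squares (the closest vector problem) in $n$ variables to within a factor $\gamma$ must use a polynomial of degree $\exp(\Omega(n/\gamma))$. As a consequence, every exact hyperbolic formulation of the cut polytope on $N$ nodes has degree $2^{\Omega(N/\log N)}$, whereas degree $2^N$ suffices.

The bounds are unconditional. They limit neither the number of variables in the formulation nor the cost of evaluating the polynomial. They do not follow from bounds for semidefinite programming, because hyperbolicity cones need not have semidefinite lifts.
\end{abstract}

\maketitle

\section{{\bf Introduction}}

A standard way to attack a discrete optimization problem is to surround its feasible points with a tractable convex set. Consider, for example, integer least squares,
\[ \left. \begin{array}{rl} \min & \|Ax-c\|^2 \\ \textrm{s.t.} & x\in\Z^n \end{array} \quad \right\} \, \textrm{ILS} \; , \]
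known in the study of lattices as the closest vector problem. The objective is an affine function of the pair $(x,xx^T)$. Thus, minimizing that affine function over a convex set containing these pairs gives a lower bound on the optimal value. The convex set is chosen once, and the instance enters only through the objective. How complicated must the set be if the lower bound is always to be a good one?

For linear programming, questions of this kind go back to Yannakakis \cite{Yan}. Exponential lower bounds were obtained for the cut and traveling salesman polytopes by Fiorini, Massar, Pokutta, Tiwary and de Wolf \cite{FMPTW}, for approximate formulations by Braun, Fiorini, Pokutta and Steurer \cite{BFPS}, and for matchings by Rothvo\ss\ \cite{Rot}. For semidefinite programming, Lee, Raghavendra and Steurer \cite{LRS} showed that the cut polytope on $N$ nodes requires matrices of size $2^{\Omega(N^{2/13})}$. Very recently, exponential semidefinite bounds have appeared for matchings \cite{OAIm} and for constraint satisfaction problems \cite{KL}.

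The next class in line is hyperbolic programming, introduced by G\"uler \cite{Gul}. Here the degree $k$ of a polynomial takes the place of the size of a matrix. Interior-point methods halve the duality gap in $O(\sqrt k)$ iterations, and so does the affine-scaling method of Renegar and Sondjaja \cite{RS}. Part of their motivation was that a large conic program can be relaxed to a hyperbolic program of lower degree \cite{Ren}, in the hope of still obtaining an approximate solution. Raghavendra, Ryder, Srivastava and Weitz \cite{RRSW} asked whether hyperbolicity cones can be used to obtain better algorithms for combinatorial problems.

The semidefinite bounds do not answer this question. It is now known that some hyperbolicity cones are not spectrahedral \cite{OAIa}, and that some have no semidefinite lift of any size \cite{OAIb}. Nor do conjectures from computational complexity apply, because a hyperbolic polynomial of modest degree can have exponentially many independent coefficients \cite{Nui,RRSW}. The same fact defeats the counting arguments used for semidefinite lifts \cite{BDP}. The closest earlier result of which we are aware is due to Saunderson \cite{Sau}. It bounds the degree from below by a neighborliness parameter, a quantity which cannot exceed the dimension of the set being lifted. We know of no published lower bound that is superpolynomial.

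We show that approximating ILS to within a factor $\gamma$ requires degree $\exp(\Omega(n/\gamma))$, even when all of the integers involved are bounded by $n^7$. The degree is thus exponential in $n$ for every constant factor, and is superpolynomial for factors as large as $n^{0.99}$. For the cut polytope we obtain $2^{\Omega(N/\log N)}$, which is optimal up to the logarithm in the exponent. As the dimension of the cone is unrestricted, the bounds apply in particular to derivative relaxations of arbitrarily large linear and semidefinite programs. (We claim no improvement in the special case of semidefinite programming.)

The proof has two parts. The first concerns \emph{sections} of hyperbolicity cones. Power sums of eigenvalues are polynomials of low degree, and such polynomials cannot distinguish a good binary code from its cosets. So a section of small degree that contains the code must nearly contain a point far from the code. The second part converts a \emph{lift} into a section. We choose the data of ILS at random, and average the lifted points over all $x$ having a prescribed residual vector. However the lift was designed, the average is then a very smooth function of the residual. Near zero, after symmetrizing over signs, it is essentially an affine function of the squared residuals, and the first part applies.

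The Main Theorem is stated in \S\ref{sect.b}. In \S\ref{sect.c} we put lifts into a normal form. The first part of the proof occupies \S\ref{sect.d}, the second occupies \S\S\ref{sect.e}--\ref{sect.f}, and the two are joined in \S\ref{sect.g}. The final section treats the cut polytope and dual cones, and ends with a conjecture.

Several ingredients are borrowed. Using a random instance to force low-degree behavior is the idea behind the work of Razborov \cite{Raz}, Sherstov \cite{She}, and Lee, Raghavendra and Steurer \cite{LRS}; our second-moment computation is patterned on the leftover hash lemma \cite{ILL}. Interpolation at squares comes from the literature on approximate degree (cf.\ \v{S}palek \cite{Spa}). Studying a lift near a zero of the objective is in the spirit of Scheiderer \cite{Sch}. The normalization in \S\ref{sect.c} plays the role of the rescaling in \cite{BDP}, and turning codes into hard lattice instances is classical \cite{ABSS}. Unlike the semidefinite argument of \cite{LRS}, ours uses neither square roots of matrices nor sums of squares, tools which a general hyperbolicity cone lacks.

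\section{{\bf Preliminaries, and the Main Theorem}} \label{sect.b}

Let $\mathcal E$ be a finite-dimensional real vector space. A homogeneous polynomial $p:\mathcal E\to\R$ of degree $k\geq1$ is \emph{hyperbolic in direction $e$} if $p(e)\neq0$ and, for each $v\in\mathcal E$, the polynomial $\lambda\mapsto p(\lambda e-v)$ has only real roots. These roots $\lambda_1(v),\ldots,\lambda_k(v)$ are the \emph{eigenvalues} of $v$ in direction $e$. The eigenvalues of $se\pm v$ are $s\pm\lambda_i(v)$.

Let $\Lpp$ be the set of vectors whose eigenvalues are all positive, and $\Lp$ the set whose eigenvalues are all non-negative. We call $\Lp$ a \emph{hyperbolicity cone of degree $k$}. It need not be pointed. We rely on the following theorem \cite{Gar} (see also \cite{Ren}).

\begin{garding_thm}
The set $\Lpp$ is an open convex cone whose closure is $\Lp$. The polynomial $p$ is hyperbolic in every direction $e'\in\Lpp$, and replacing $e$ by $e'$ changes neither cone.
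\end{garding_thm}

In particular, $\Lp+\Lpp\subseteq\Lpp$. Also, a point of $\Lp$ lies in $\Lpp$ precisely when $p$ is nonzero there.

\begin{lemma} \label{lem.power}
Fix $e\in\Lpp$, and take eigenvalues in direction $e$.
\begin{enumerate}
\item If $q$ is a univariate polynomial, then $v\mapsto\sum_iq(\lambda_i(v))$ is a polynomial of degree at most $\deg q$. Moreover, $\sum_i\lambda_i(v)=Dp(e)[v]/p(e)$.
\item The function $\|v\|_e^2:=\sum_i\lambda_i(v)^2$ is a positive semidefinite quadratic form. If $\|v\|_e<s$, then $se-v\in\Lpp$.
\end{enumerate}
\end{lemma}
\pf In the identity $p(\lambda e-v)=p(e)\prod_i(\lambda-\lambda_i(v))$, the coefficient of $\lambda^{k-j}$ is a form of degree $j$ in $v$. By the Newton--Girard identities, so is $\sum_i\lambda_i(v)^j$. Comparing coefficients of $\lambda^{k-1}$ gives the formula for $\sum_i\lambda_i(v)$. The last claim holds because $|\lambda_i(v)|\leq\|v\|_e$. \done

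\begin{definition}
A convex set $Q$ has a \emph{hyperbolic lift of degree $k$} if $Q=\pi(\Lp\cap\mathcal A)$, where $\Lp$ is a hyperbolicity cone of degree $k$ in a space of any finite dimension, $\mathcal A$ is an affine subspace, and $\pi$ is an affine map.
\end{definition}

A linear program with $k$ inequalities gives a lift of degree $k$, as does a semidefinite program with $k\times k$ matrices.

Now let
\[ Z_n:=\{x\in\Z^n:\|x\|_\infty\leq n^7\} \; . \]
By a \emph{relaxation of ILS} we mean a convex set $Q\subseteq\R^n\times\mathbb S^n$ which contains $(x,xx^T)$ for every $x\in Z_n$, where $\mathbb S^n$ is the space of symmetric matrices. The objective of ILS becomes
\[ \ell_{A,c}(x,Y):=\mathrm{tr}(A^TAY)-2c^TAx+\|c\|^2 \; . \]
For $\gamma\geq1$, we say $Q$ \emph{achieves factor $\gamma$} if
\[ \inf_Q\,\ell_{A,c}\ \geq\ \frac1{\gamma^2}\,\min_{x\in\Z^n}\|Ax-c\|^2 \]
whenever $A$ has at most $n$ rows, and the entries of $A$ and $c$ are integers of absolute value at most $n^7$. (As is customary for lattices, $\gamma$ compares distances rather than their squares.) A linear program with one variable for each point of $Z_n$ achieves factor $1$, and has degree $2^{O(n\log n)}$.

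\begin{main_thm}
There is an absolute constant $n_0$ for which the following holds. Assume $n\geq n_0$ and $\gamma\geq1$. If a relaxation of ILS achieves factor $\gamma$ and has a hyperbolic lift of degree $k$, then
\[ k\ \geq\ \frac18\,\exp\Big(\frac{n}{210\,\gamma}\Big) \; . \]
\end{main_thm}

The cut polytope on $N$ nodes is the convex hull of the incidence vectors of the cuts of the complete graph. Having $2^{N-1}$ vertices, it has a lift of degree $2^{N-1}$.

\begin{cor} \label{cor.cut}
Every hyperbolic lift of the cut polytope on $N$ nodes has degree $2^{\Omega(N/\log N)}$. Every hyperbolic lift of the traveling salesman polytope on $N$ cities has degree $2^{\Omega(\sqrt N/\log N)}$.
\end{cor}

Hyperbolicity cones are not self-dual in general, so it is a separate question whether the dual cones $\Lp^*$ can do better.

\begin{cor} \label{cor.dual}
Assume the cut polytope on $N$ nodes equals $\pi(\Lp^*\cap\mathcal A)$, where $\Lp$ is a hyperbolicity cone of degree $k$, $\pi$ is affine, and the affine space $\mathcal A$ meets the interior of $\Lp^*$. Then $k\geq2^{\Omega(\sqrt{N/\log N})}$.
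\end{cor}

The corollaries are proven in \S\ref{sect.h}.

\section{{\bf Cones of Signed Measures}} \label{sect.c}

For a finite set $Z$, we regard $\mu\in\R^Z$ as a signed measure, and write $\lin\mu,f\rin=\sum_x\mu(x)f(x)$. Thus $\lin\mu,1\rin$ is the total mass. The unit mass at $x$ is denoted $\delta_x$. Call a hyperbolicity cone in $\R^Z$ \emph{admissible} if it contains all non-negative measures.

Every lift gives rise to an admissible cone.

\begin{lemma} \label{lem.pull}
Let $\Lp$ be a hyperbolicity cone of degree $k$, and let $a:Z\to\Lp$ be any map. Put $a(\mu):=\sum_x\mu(x)a(x)$. Then
\begin{equation} \label{eqn.pull}
\{\mu\in\R^Z:\ a(\mu)\in\Lp \textrm{ and } \lin\mu,1\rin\geq0\}
\end{equation}
is an admissible hyperbolicity cone of degree at most $k+1$.
\end{lemma}
\pf Let $L$ be the span of the vectors $a(x)$, and fix $e\in\Lpp$. Suppose $p$ vanishes identically on $L$, and $k\geq2$. The derivative $v\mapsto Dp(v)[e]$ is hyperbolic in direction $e$, and for it the eigenvalues of $v$ are the critical points of $\lambda\mapsto p(\lambda e-v)$.

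If $v\in L$, then $0$ is an eigenvalue of $v$ for $p$. When all of these eigenvalues are non-negative, so are the critical points. When one of them is negative, Rolle's theorem gives a negative critical point. Hence the cones of $p$ and of its derivative have the same intersection with $L$, and we may replace $p$ by the derivative.

Repeat this step as long as possible. If we end with a linear form vanishing on $L$, then $L\subseteq\Lp$ and (\ref{eqn.pull}) is a half-space, so we are done. Otherwise $\mu\mapsto p(a(\mu))$ is a nonzero polynomial, and so is nonzero at some $\mu_0$ with positive entries. Then $a(\mu_0)\in\Lpp$. By G\aa rding's Theorem, $\mu\mapsto\lin\mu,1\rin\,p(a(\mu))$ is hyperbolic in direction $\mu_0$, and its cone is (\ref{eqn.pull}). \done

The next lemma is the reason that the dimension of the lift plays no role.

\begin{lemma} \label{lem.center}
If $\Lp\subseteq\R^Z$ is admissible and has degree at most $k$, there is a probability measure $e^*\in\Lpp$ satisfying $\|\delta_x\|_{e^*}\leq k$ for all $x\in Z$.
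\end{lemma}
\pf Measures with positive entries are interior to $\Lp$, and thus lie in $\Lpp$. Choose the sign of $p$ to be positive there, and let $e^*$ maximize $p$ over the probability measures. Then $p(e^*)>0$, so $e^*\in\Lpp$. Optimality and Euler's identity give
\[ Dp(e^*)[\delta_x]\leq Dp(e^*)[e^*]\leq k\,p(e^*) \; . \]
By Lemma~\ref{lem.power}, the eigenvalues of $\delta_x$ in direction $e^*$ sum to at most $k$. As they are non-negative, the claim follows. \done

\section{{\bf Codes, and Sections of Hyperbolicity Cones}} \label{sect.d}

From here on, $r$ is an integer exceeding a sufficiently large absolute constant. We identify $\mathbb F_2^r$ with $\{0,1\}^r\subset\R^r$, and write $\one$ for the vector of all ones.

\begin{lemma} \label{lem.code}
There exist a linear code $C\subseteq\mathbb F_2^r$ containing $\one$, and a coset $C'$ of $C$, such that every nonzero word of $C^\perp$, and every word of $C'$, has weight greater than $r/10$.
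\end{lemma}
\pf The number $V$ of words of weight at most $r/10$ satisfies $V\leq2^{0.47r}$, by the entropy bound. Let $D$ be a maximal linear code having no nonzero word of weight at most $r/10$. By maximality, every word is within distance $r/10$ of $D$, so $|D|\geq2^r/V$.

Put $C=D^\perp+\{0,\one\}$. Then $C^\perp\subseteq D$ and $|C|\leq2V$. Since $2V^2<2^r$, some word is at distance greater than $r/10$ from $C$. Let $C'$ be its coset. \done

Fix $C$ and $C'$. The following proposition says that a section of small degree cannot separate them well.

\begin{prop} \label{prop.section}
Let $\Lp\subseteq\mathcal E$ be a hyperbolicity cone of degree at most $k$, where $\ln(4k)\leq r/11$. Assume $g:\R^r\to\mathcal E$ is affine, and $g(b)\in\Lpp$ for all $b\in C$. Then there exists $b'\in C'$ for which
\[ g(b')+\theta\,g(\tfrac12\one)\in\Lp \; ,\qquad\textrm{where }\ \theta:=\Big(\frac{11\ln(4k)}{r}\Big)^2\leq1 \; . \]
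\end{prop}
\pf Let $e=g(\frac12\one)$. If $b\in C$, then $\one-b\in C$, and $g(b)+g(\one-b)=2e$. Hence $e\in\Lpp$, and the eigenvalues of $g(b)$ in direction $e$ lie in $[0,2]$.

Let $J=\lfloor r/20\rfloor$, so that $r/11\leq2J\leq r/10$. With $T_J$ the Chebyshev polynomial of degree $J$, define
\[ \Psi(b):=\sum_iT_J\big(1-\lambda_i(g(b))\big)^2 \; . \]
By Lemma~\ref{lem.power}, $\Psi$ is a polynomial of degree at most $2J$. Since $|T_J|\leq1$ on $[-1,1]$, we have $\Psi\leq k$ on $C$.

As $C^\perp$ has no nonzero word of weight at most $2J$, any $2J$ coordinates of a random word of $C$ are uniformly distributed. The same is then true for $C'$. Thus $\Psi$ has the same average on $C$ and on $C'$, and some $b'\in C'$ satisfies $\Psi(b')\leq k$.

Put $s=\ln(4k)/(2J)\leq1$. Then $T_J(\cosh s)=\cosh(Js)>\frac12\exp(Js)=\sqrt k$. Since $T_J$ increases on $[1,\infty)$, each eigenvalue $\lambda$ of $g(b')$ satisfies
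\[ 1-\lambda<\cosh s\leq1+s^2\leq1+\theta \; . \]
Hence the eigenvalues of $g(b')+\theta e$ are non-negative. \done

The code also determines our instances of ILS. Let $\mathcal H$ be the set of pairs $(A,b')$ such that $b'\in C'$, and $A$ is an $r\times8r$ integer matrix whose entries have absolute value at most $(8r)^7$, and whose columns, reduced modulo $2$, lie in $C$. For such a pair and any integer vector $x$, the reduction of $Ax+b'$ lies in $C'$. Consequently,
\begin{equation} \label{eqn.gap}
(A,b')\in\mathcal H \textrm{ and } x\in\Z^{8r}\quad\Rightarrow\quad\|Ax+b'\|^2>r/10 \; .
\end{equation}

We will need coordinates on lattices defined by codes. If $D\subseteq\mathbb F_2^N$ is a linear code, put it in systematic form. Then, after a permutation of coordinates, the lattice $\{v\in\Z^N:v\bmod2\in D\}$ has a basis matrix of the form
\begin{equation} \label{eqn.basis}
G=\begin{pmatrix}\mathrm{Id}&0\\M&2\,\mathrm{Id}\end{pmatrix} \; ,\qquad\textrm{and hence}\quad\|G^{-1}y\|_\infty\leq N\|y\|_\infty \; ,
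\end{equation}
where $M$ has entries in $\{0,1\}$.

\section{{\bf Extrapolating Across Parity}} \label{sect.e}

No cones appear in this section. We show that, as far as polynomials can tell, a small integer may be replaced by a signed combination of integers of the opposite parity. Moreover, only a tiny part of the combination is far from the origin. Fix
\[ d:=r^2,\qquad K:=36r^3,\qquad S:=1+Kd\leq37r^5,\qquad\epsilon:=14/K^2 \; . \]
For $\sigma\in\{0,1\}$, let $\rho_\sigma:=\frac12(\delta_\sigma+\delta_{-\sigma})$, a probability measure on $\Z$.

\begin{lemma} \label{lem.extra}
For $\sigma\in\{0,1\}$, there is a signed measure $\kappa_\sigma$, supported on the integers $t\equiv\sigma\pmod2$ with $|t|\leq S$, such that
\begin{equation} \label{eqn.extra}
\lin\rho_\sigma+\kappa_\sigma,\,q\rin=\lin\rho_{1-\sigma},\,q\rin\quad\textrm{for all polynomials $q$ of degree at most $2d$} \; ,
\end{equation}
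and such that $\|\kappa_\sigma\|_1\leq\epsilon$ and $\sum_t|\kappa_\sigma(t)|\,t^2\leq5d$.
\end{lemma}
\pf Let $t_l=\sigma+Kl$ for $l=0,\ldots,d$. Define
\[ \omega_l:=\prod_{i\neq l}\frac{(1-\sigma)^2-t_i^2}{t_l^2-t_i^2} \; ,\qquad\kappa_\sigma:=\sum_{l=0}^d\frac{\omega_l}2\,(\delta_{t_l}+\delta_{-t_l})-\rho_\sigma \; . \]
For odd polynomials, both sides of (\ref{eqn.extra}) vanish. For even ones, (\ref{eqn.extra}) is Lagrange interpolation in the variable $t^2$.

Assume $l\geq1$. In $\omega_l$, the factor with $i=0$ has absolute value $1/(t_l^2-\sigma^2)$. A factor with $i\geq1$ has absolute value at most $(1+1/K)^2\,i^2/|l^2-i^2|$. Now $(1+1/K)^{2d}\leq2$, and
\[ \prod_{1\leq i\leq d,\ i\neq l}\frac{i^2}{|l^2-i^2|}=\frac{2\,(d!)^2}{(d-l)!\,(d+l)!}\leq2 \; . \]
Therefore,
\[ |\omega_l|\leq\frac4{t_l^2-\sigma^2}\leq\frac4{K^2l^2} \; . \]
Thus $\sum_{l\geq1}|\omega_l|\leq7/K^2$. Since $\omega_0-1=-\sum_{l\geq1}\omega_l$, we obtain $\|\kappa_\sigma\|_1\leq\epsilon$. Finally,
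\[ \sum_t|\kappa_\sigma(t)|\,t^2=\sigma^2\|\kappa_\sigma\|_1+\sum_{l\geq1}|\omega_l|\,(t_l^2-\sigma^2)\leq\epsilon+4d\leq5d \; , \]
as claimed. \done

We now pass to vectors $\eta\in\Z^I$, where $I:=\{1,\ldots,r\}\times\{0,1\}$. A word $b$ is encoded by $\eta_{j,0}^2=b_j$ and $\eta_{j,1}^2=1-b_j$. The point of using two coordinates for each bit is that the Hamming distance from $b$ to any word $b'$ is then a sum of squares, namely $\sum_j\eta_{j,b'_j}^2$.

Define $\eta^0\in\Z^I$ by $\eta^0_{j,\sigma}=\sigma$, and let
\begin{align*}
\mathcal L&:=\{v\in\Z^I:\textrm{for some $b\in C$, }\ v_{j,0}\equiv v_{j,1}\equiv b_j\!\!\pmod2\ \textrm{ for all $j$}\} \; ,\\
\mathcal F&:=\{\eta\in\eta^0+\mathcal L:\ \|\eta\|_\infty\leq S\} \; .
\end{align*}
For $b\in\{0,1\}^r$, define two product measures on $\Z^I$:
\[ \rho^b:=\bigotimes_{j=1}^r\,(\rho_{b_j}\otimes\rho_{1-b_j}) \; ,\qquad\tilde\rho^{\,b}:=\bigotimes_{(j,\sigma)\in I}(\rho_\sigma+b_j\kappa_\sigma) \; . \]
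The first is the encoding of $b$ with random signs, and is supported on $\mathcal F$ when $b\in C$. The second is its extrapolated version, and is supported on $\mathcal F$ for \emph{every} $b$.

For $T\subseteq I$, let $\kappa^T$ be the product measure having factor $\kappa_\sigma$ at each $(j,\sigma)\in T$, and factor $\rho_\sigma$ at each $(j,\sigma)\notin T$. Expanding the product gives
\begin{equation} \label{eqn.expand}
\tilde\rho^{\,b}=\sum_{T\subseteq I}\Big(\prod_{(j,\sigma)\in T}b_j\Big)\,\kappa^T \; .
\end{equation}
We separate the affine part from the rest by defining
\[ \alpha^b:=\kappa^\emptyset+\sum_{(j,\sigma)\in I}b_j\,\kappa^{\{(j,\sigma)\}}\quad(b\in\R^r) \; ,\qquad w:=\sum_{|T|\geq2}|\kappa^T| \; , \]
where absolute values are taken entrywise. Both measures are supported on $\mathcal F$.

\begin{prop} \label{prop.affine}
These measures have the following properties.
\begin{enumerate}
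\item For $b\in\{0,1\}^r$, the measure $\alpha^b+w-\tilde\rho^{\,b}$ is non-negative.
\item For $b\in\{0,1\}^r$, the measure $\nu^b:=\rho^b-\tilde\rho^{\,b}$ satisfies $\|\nu^b\|_1\leq3$. It annihilates every polynomial having degree at most $2d$ in each variable.
\item For $b\in\R^r$, we have $\lin\alpha^b,1\rin=1$, $\lin\alpha^b,\eta_{j,0}^2\rin=b_j$ and $\lin\alpha^b,\eta_{j,1}^2\rin=1-b_j$.
\item $\lin w,\|\eta\|^2\rin\leq1/(2r)$.
\end{enumerate}
\end{prop}
\pf Part (1) is immediate from (\ref{eqn.expand}). Let $R=2r$, and note $R\epsilon\leq1/2$. Then $\|\nu^b\|_1\leq1+(1+\epsilon)^R\leq3$. By (\ref{eqn.extra}), $\rho^b$ and $\tilde\rho^{\,b}$ agree on every monomial with exponents at most $2d$, giving (2). Part (3) follows from $\lin\kappa_\sigma,1\rin=0$ and $\lin\kappa_\sigma,t^2\rin=1-2\sigma$, both of which are cases of (\ref{eqn.extra}).

For (4), if $|T|=s$, then Lemma~\ref{lem.extra} gives $\lin|\kappa^T|,\|\eta\|^2\rin\leq5d\,s\,\epsilon^{s-1}+R\,\epsilon^s$. Moreover,
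\[ \sum_{s\geq2}\binom Rs s\,\epsilon^{s-1}=R\big((1+\epsilon)^{R-1}-1\big)\leq2R^2\epsilon \; ,\qquad\sum_{s\geq2}\binom Rs\epsilon^s\leq(R\epsilon)^2\leq R\epsilon \; . \]
Hence $\lin w,\|\eta\|^2\rin\leq11\,dR^2\epsilon=616\,dr^2/K^2\leq1/(2r)$. \done

\section{{\bf Hiding the Residuals from the Lift}} \label{sect.f}

The measure $\nu^b$ is invisible to polynomials. In this section we make it nearly invisible to an arbitrary lift, by letting $\eta$ be the residual of a random system of equations.

Let $P$ be the probability distribution on $\mathcal L$ given by
\[ P(v):=\frac1{\Sigma}\prod_{i\in I}\max\Big\{0,\ 1-\frac{v_i^2}{(8S)^2}\Big\}^{d} \; , \]
and put $P=0$ off $\mathcal L$. The normalizing constant satisfies $\Sigma\geq1$, as is seen from the term $v=0$.

\begin{lemma} \label{lem.window}
If $b\in C$, then
\[ \sum_{y\in\Z^I}\Big|\sum_\eta\nu^b(\eta)\,P(y+\eta)\Big|\ \leq\ 3\cdot2^{-6r} \; . \]
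\end{lemma}
\pf The measure $\nu^b$ is supported on $\mathcal F$, and $2\eta^0\in\mathcal L$. So the inner sum vanishes unless $y\in\eta^0+\mathcal L$ and $\|y\|_\infty\leq9S$. There are at most $(19S)^{2r}$ such vectors $y$, and for each of them, $y+\mathcal F\subseteq\mathcal L$.

If $\|y\|_\infty\leq7S$, then $\eta\mapsto P(y+\eta)$ agrees on $\mathcal F$ with a polynomial of degree $2d$ in each variable. The inner sum is then zero, by Proposition~\ref{prop.affine}(2).

Otherwise, some coordinate satisfies $|y_i+\eta_i|\geq6S$ for all $\eta\in\mathcal F$. Then $P(y+\eta)\leq(7/16)^d\leq2^{-d}$, and the inner sum has absolute value at most $3\cdot2^{-d}$. Finally, $(19S)^{2r}2^{-d}\leq2^{-6r}$ for large $r$, because $d=r^2$ and $S\leq37r^5$. \done

Let $G$ be a basis matrix for $\mathcal L$ as in (\ref{eqn.basis}). Let $B$ be a random matrix with $6r$ columns, drawn independently from $P$. Write $x\in\Z^{8r}$ as $x=(z,u)$, where $z\in\Z^{6r}$ and $u\in\Z^{2r}$. The \emph{residual} of $x$ is
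\[ \eta_B(x):=\eta^0+Bz-Gu \; . \]
For $\eta\in\mathcal F$, let $\mu^B_\eta$ be the distribution of the point
\[ x=\big(z,\ G^{-1}(\eta^0+Bz-\eta)\big) \; ,\qquad\textrm{$z$ uniform in $\{0,1\}^{6r}$} \; . \]
This point is integral, and its residual is $\eta$. The entries of $B$ have absolute value at most $8S$, so by (\ref{eqn.basis}),
\[ \|x\|_\infty\leq2r\,(1+48rS+S)\leq3700\,r^7\leq(8r)^7 \; . \]
Thus $\mu^B_\eta$ is a probability measure on $Z_{8r}$. For a signed measure $\nu$ on $\mathcal F$, put
\[ \mu^B[\nu]:=\sum_\eta\nu(\eta)\,\mu^B_\eta \; . \]
For every function $F$ of the residual, we then have
\begin{equation} \label{eqn.push}
\lin\mu^B[\nu],\,F\circ\eta_B\rin=\lin\nu,F\rin \; .
\end{equation}

\begin{prop} \label{prop.hide}
Let $\|\cdot\|_*^2$ be a positive semidefinite quadratic form on $\R^{Z_{8r}}$, satisfying $\|\delta_x\|_*\leq k$ for all $x$. Then, for each $b\in C$,
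\[ \Ex_B\,\big\|\mu^B[\nu^b]\big\|_*^2\ \leq\ 18\,k^2\,2^{-6r} \; . \]
\end{prop}
\pf Let $\lin\ ,\ \rin_*$ be the associated bilinear form, and interpret $\delta_x$ as zero when $x\notin Z_{8r}$. For $z\in\{0,1\}^{6r}$ and $v\in\mathcal L$, define
\[ \psi_z(v):=\sum_\eta\nu^b(\eta)\,\delta_{(z,\,G^{-1}(\eta^0+v-\eta))} \; . \]
Then $\|\psi_z(v)\|_*\leq3k$, and $\mu^B[\nu^b]=\Ex_z\,\psi_z(Bz)$. Hence, for independent $z$ and $z'$,
\[ \Ex_B\big\|\mu^B[\nu^b]\big\|_*^2=\Ex_{z,z'}\,\Ex_B\,\lin\psi_z(Bz),\,\psi_{z'}(Bz')\rin_* \; . \]
The pairs with $z=z'$ contribute at most $9k^2\,2^{-6r}$.

Assume $z\neq z'$. By symmetry, we may suppose $z_i=0$ and $z'_i=1$ for some $i$. Condition on all columns of $B$ other than the $i$th. Then $Bz$ is fixed, whereas $Bz'=v_0+v$, with $v_0\in\mathcal L$ fixed and $v$ drawn from $P$. Substituting $y=v-\eta$ gives
\[ \Ex_v\,\psi_{z'}(v_0+v)=\sum_{y\in\eta^0+\mathcal L}\Big(\sum_\eta\nu^b(\eta)\,P(y+\eta)\Big)\,\delta_{(z',\,G^{-1}(\eta^0+v_0+y))} \; . \]
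By Lemma~\ref{lem.window}, this vector has seminorm at most $3k\,2^{-6r}$. The Cauchy--Schwarz inequality now shows $|\Ex_B\lin\psi_z(Bz),\psi_{z'}(Bz')\rin_*|\leq9k^2\,2^{-6r}$. Adding the two contributions completes the proof. \done

\section{{\bf Proof of the Main Theorem}} \label{sect.g}

The pieces combine into the following statement, which should be compared with (\ref{eqn.gap}).

\begin{prop} \label{prop.key}
Let $\Lp\subseteq\R^{Z_{8r}}$ be an admissible hyperbolicity cone of degree at most $k$, where $\ln(4k)\leq r/11$. Then there exist $(A,b')\in\mathcal H$ and $\mu\in\Lp$ satisfying $\lin\mu,1\rin=1$ and
\[ \sum_x\mu(x)\,\|Ax+b'\|^2\ \leq\ \frac{63\,\ln^2(4k)}r \; . \]
\end{prop}
\pf Let $e^*$ be as in Lemma~\ref{lem.center}. Apply Proposition~\ref{prop.hide} with the form $\|\cdot\|_{e^*}^2$, and sum over $b\in C$. This gives
\[ \Ex_B\sum_{b\in C}\big\|\mu^B[\nu^b]\big\|_{e^*}^2\leq18\,k^2\,2^{-5r}<2^{-4r} \; , \]
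the last inequality because $4k\leq\exp(r/11)$. We can therefore fix $B$ so that
\begin{equation} \label{eqn.small}
\big\|\mu^B[\nu^b]\big\|_{e^*}<4^{-r}\quad\textrm{for all $b\in C$} \; .
\end{equation}

Define an affine map $g:\R^r\to\R^{Z_{8r}}$ by
\[ g(b):=\mu^B[\alpha^b]+\xi \; ,\qquad\textrm{where }\ \xi:=\mu^B[w]+4^{-r}e^* \; . \]
Note that $\xi$ is a non-negative measure. For $b\in C$, we have $\tilde\rho^{\,b}=\rho^b-\nu^b$, and so
\[ g(b)=\mu^B[\alpha^b+w-\tilde\rho^{\,b}]\ +\ \mu^B[\rho^b]\ +\ \big(4^{-r}e^*-\mu^B[\nu^b]\big) \; . \]
The first two terms are non-negative measures, by Proposition~\ref{prop.affine}(1), and thus lie in $\Lp$. The third lies in $\Lpp$, by (\ref{eqn.small}) and Lemma~\ref{lem.power}. Hence $g(b)\in\Lpp$ for all $b\in C$.

Proposition~\ref{prop.section} now provides $b'\in C'$ for which
\[ \bar\mu:=g(b')+\theta\,g(\tfrac12\one)\in\Lp \; . \]
By (\ref{eqn.push}) and Proposition~\ref{prop.affine}(3), the mass of $\bar\mu$ is at least $1$.

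Let $A$ consist of the rows of $[\,B\mid-G\,]$ indexed by $(j,b'_j)$, for $j=1,\ldots,r$. The columns of $B$ and $G$ lie in $\mathcal L$, and have entries of absolute value at most $8S\leq(8r)^7$. Thus $(A,b')\in\mathcal H$. Moreover, since $\eta^0_{j,b'_j}=b'_j$,
\[ f(x):=\|Ax+b'\|^2=\sum_{j=1}^r\eta_B(x)_{j,b'_j}^2 \; . \]
It remains to evaluate $\lin\bar\mu,f\rin$. By (\ref{eqn.push}) and Proposition~\ref{prop.affine}(3),
\[ \lin\mu^B[\alpha^b],f\rin=\sum_j|b_j-b'_j|\qquad\textrm{for $b\in[0,1]^r$} \; . \]
This equals $0$ at $b=b'$, and equals $r/2$ at $b=\frac12\one$. On $Z_{8r}$ we have $f\leq4r(8r)^{30}$, so Proposition~\ref{prop.affine}(4) gives
\[ \lin\xi,f\rin\leq\frac1{2r}+4^{-r}\cdot4r(8r)^{30}\leq\frac1r \; . \]
Consequently, using $\theta\leq1$ and $\ln(4k)>1$,
\[ \lin\bar\mu,f\rin\ \leq\ \frac{\theta r}2+\frac{1+\theta}r\ \leq\ \frac{60.5\,\ln^2(4k)+2}r\ \leq\ \frac{63\,\ln^2(4k)}r \; . \]
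To finish, let $\mu$ be $\bar\mu$ divided by its mass. \done

\noindent{\bf Proof of the Main Theorem:} Let $r=\lfloor n/8\rfloor$. Regard $Z_{8r}$ as a subset of $Z_n$ by appending zeros, and likewise append zero columns to the matrices in $\mathcal H$.

Write $Q=\pi(\Lp\cap\mathcal A)$. For each $x\in Z_{8r}$, choose $a(x)\in\Lp\cap\mathcal A$ with $\pi(a(x))=(x,xx^T)$. Lemma~\ref{lem.pull} gives an admissible cone of degree at most $k+1\leq2k$.

If $\ln(8k)>r/11$, the theorem holds. Otherwise, let $(A,b')$ and $\mu$ be given by Proposition~\ref{prop.key} for this cone, with $2k$ in place of $k$. Then $a(\mu)\in\Lp$. As $\mu$ has mass $1$, we also have $a(\mu)\in\mathcal A$. Hence $\pi(a(\mu))\in Q$, and
\[ \inf_Q\,\ell_{A,-b'}\ \leq\ \sum_x\mu(x)\,\|Ax+b'\|^2\ \leq\ \frac{63\,\ln^2(8k)}r \; . \]
On the other hand, $Q$ achieves factor $\gamma$, so by (\ref{eqn.gap}) the left side exceeds $r/(10\gamma^2)$. Thus, for large $n$,
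\[ \ln(8k)>\frac r{\sqrt{630}\,\gamma}\geq\frac n{210\,\gamma} \; , \]
which is the asserted bound. \done

\section{{\bf The Cut Polytope, Dual Cones, and a Conjecture}} \label{sect.h}

The cut polytope on $N+1$ nodes is linearly isomorphic to the correlation polytope
\[ \COR_N:=\mathrm{conv}\{\beta\beta^T:\beta\in\{0,1\}^N\} \]
(see \cite{DS}), so we work with the latter. Every polynomial of degree at most two in $\beta\in\{0,1\}^N$ is an affine function of $\beta\beta^T$.

\vspace{2mm}
\noindent{\bf Proof of Corollary~\ref{cor.cut}:} Let $n$ be the largest integer with $n\lceil\log_2(2n^7+1)\rceil\leq N$, so that $n=\Omega(N/\log N)$. Binary expansion gives an affine map $\beta\mapsto x(\beta)$ from $\{0,1\}^N$ to $\Z^n$ whose image contains $Z_n$.

The pair $(x(\beta),x(\beta)x(\beta)^T)$ is an affine function of $\beta\beta^T$. Let $Q$ be the image of $\COR_N$ under this function. Then $Q$ is a relaxation of ILS. It achieves factor $1$, being a convex hull of pairs $(x,xx^T)$ with $x$ integral. A lift of $\COR_N$ is also a lift of $Q$, so the Main Theorem gives the first claim.

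Fiorini et al.\ \cite{FMPTW} show that $\COR_N$ is a linear image of a face of the traveling salesman polytope on $O(N^2)$ cities. (Any larger number of cities also serves, as is seen by forcing an edge into the tour and contracting it.) Passing to a face only shrinks $\mathcal A$, and taking a linear image only changes $\pi$. The second claim follows. \done

\noindent{\bf Proof of Corollary~\ref{cor.dual}:} Assume $\COR_N=\pi(\Lp^*\cap\mathcal A)$. We exchange the roles of points and instances.

Let $\mathcal M=\{v\in\Z^r:v\bmod2\in C\}$, and fix $b^*\in C'$. Using a basis (\ref{eqn.basis}) for $\mathcal M$ and binary expansion, we obtain an affine map $\beta\mapsto(A(\beta),c(\beta))$ on $O(r^2\log r)$ bits with two properties. For every $\beta$, the columns of $A(\beta)$ and the vector $c(\beta)-b^*$ lie in $\mathcal M$. Also, the image of the map contains $\mathcal H$. We choose $r=\Omega(\sqrt{N/\log N})$ so that $N$ bits suffice.

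Just as in (\ref{eqn.gap}), for each $x\in Z_{8r}$ the quadratic polynomial
\[ \beta\mapsto\|A(\beta)x+c(\beta)\|^2-r/10 \]
is positive on $\{0,1\}^N$. It thus defines a non-negative affine function $h_x$ on $\COR_N$. Because $\mathcal A$ meets the interior of $\Lp^*$, conic duality provides $a(x)\in\Lp$ and $a_0(x)\geq0$ for which
\[ h_x(\pi(s))=\lin a(x),s\rin+a_0(x)\qquad\textrm{for all $s\in\mathcal A$} \; . \]

Apply Lemma~\ref{lem.pull} to the map $x\mapsto(a(x),a_0(x))$ into $\Lp\times\R_+$, a hyperbolicity cone of degree $k+1$. We obtain an admissible cone of degree at most $k+2$. Let $\mu$ be any measure of mass $1$ in this cone, and let $(A,b')\in\mathcal H$. Choose $\beta$ encoding $(A,b')$, and $s\in\Lp^*\cap\mathcal A$ with $\pi(s)=\beta\beta^T$. Then
\[ \sum_x\mu(x)\,\|Ax+b'\|^2-\frac r{10}=\lin a(\mu),s\rin+a_0(\mu)\geq0 \; . \]
Comparing with Proposition~\ref{prop.key} shows $\ln(4(k+2))\geq r/26$. \done

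Our method leaves two matters open, and both trace back to the far-away nodes in Lemma~\ref{lem.extra}. The first is the logarithm in Corollary~\ref{cor.cut}. For the nonlinear terms of (\ref{eqn.expand}) to be negligible, each residual must range over polynomially many values, and this costs about $\log r$ binary variables per residual. We do not know whether the cut polytope requires degree $2^{\Omega(N)}$.

The second matter is that the objectives in $\mathcal H$ take values polynomially larger than their minima. That is harmless for a minimization problem such as ILS, where we obtain polynomial factors. But when the objectives are rewritten as instances of Max-Cut, the relative gap is only inverse polynomial. We conjecture that there is a fixed $\varepsilon>0$ for which no hyperbolic relaxations of polynomial degree approximate Max-Cut to within a factor $1+\varepsilon$. The results above do not establish this.

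\end{document}
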